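\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{observation}[proposition]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spanset}{Span}
\DeclareMathOperator{\Int}{int}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Rb}{\mathbb{R}}
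\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\partiali}{\partial_{\mathrm{i}}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[A flat closing theorem for convex co-compact actions]{A flat closing theorem for convex co-compact actions in real projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the flat torus theorem of Islam--Zimmer: if the convex core of a convex co-compact subgroup of $\PGL_d(\Rb)$ contains a properly embedded simplex of dimension $k$, then the group contains $\Zb^k$. In particular, such a group is word hyperbolic if and only if it does not contain $\Zb^2$. This answers a question of Danciger--Gu\'eritaud--Kassel.
\end{abstract}

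\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian manifold of non-positive curvature. By the flat torus theorem, every subgroup of $\pi_1(M)$ isomorphic to $\Zb^k$ acts co-compactly on a $k$-dimensional flat in the universal cover. The \emph{flat closing problem} asks whether, conversely, the existence of a flat forces the existence of such a subgroup. For analytic metrics it does.

\begin{theorem}[Bangert--Schroeder~\cite{BS}] If $M$ is a closed real analytic Riemannian manifold of non-positive curvature whose universal cover contains a $k$-dimensional flat, then $\pi_1(M)$ contains $\Zb^k$.
\end{theorem}

In this paper we solve the flat closing problem for convex co-compact groups of projective transformations, with no regularity assumption. We first recall the setting.

A \emph{properly convex domain} is a non-empty open set $\Omega \subset \Pb(\Rb^d)$ which is bounded and convex in some affine chart. Its stabilizer in $\PGL_d(\Rb)$ is denoted by $\Aut(\Omega)$ and preserves the Hilbert metric $H_\Omega$. Given $\Lambda \leq \Aut(\Omega)$, consider all the points of $\partial\Omega$ at which some $\Lambda$-orbit in $\Omega$ accumulates. Their convex hull in $\Omega$ is the \emph{convex core} $\Cc_\Omega(\Lambda)$.

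\begin{definition}[Danciger--Gu\'eritaud--Kassel~\cite{DGK}] An infinite discrete group $\Lambda \leq \Aut(\Omega)$ is \emph{convex co-compact} when $\Lambda \backslash \Cc_\Omega(\Lambda)$ is non-empty and compact.
\end{definition}

For instance, a discrete group which \emph{divides} $\Omega$, that is, acts co-compactly on it, is convex co-compact with core $\Omega$. The role of flats is played by the following sets.

\begin{definition} A \emph{simplex of dimension $k$} is the image in $\Pb(\Rb^d)$ of the set of combinations, with positive coefficients, of $k+1$ linearly independent vectors. The images of these vectors are its \emph{vertices}. A simplex $S \subset \Cc$ is \emph{properly embedded in $\Cc$} if the inclusion $S \hookrightarrow \Cc$ is proper.
\end{definition}

\begin{theorem}[{Islam--Zimmer~\cite[Theorem 1.6]{IZ}}]\label{thm:IZ} Let $\Lambda \leq \Aut(\Omega)$ be convex co-compact. Every maximal Abelian subgroup $A \leq \Lambda$ preserves a properly embedded simplex $S \subset \Cc_\Omega(\Lambda)$, fixes its vertices, acts co-compactly on it, and is virtually $\Zb^{\dim S}$.
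\end{theorem}

Thus the dimensions of the simplices in the core bound the ranks of the Abelian subgroups from above. Danciger--Gu\'eritaud--Kassel~\cite[Appendix A]{DGK} asked for a converse: if $\Lambda$ is not word hyperbolic, is there, for some $k \geq 2$, a maximal properly embedded simplex of dimension $k$ which is preserved by a subgroup isomorphic to $\Zb^k$? Our main result answers this question and shows that the upper bound is always attained.

\begin{theorem}\label{thm:main}(see Section~\ref{sec:proof}) Suppose that $\Lambda \leq \Aut(\Omega)$ is convex co-compact, and let $k$ be the largest dimension of a properly embedded simplex in $\Cc:=\Cc_\Omega(\Lambda)$. Then some maximal Abelian subgroup of $\Lambda$ preserves a properly embedded simplex $S \subset \Cc$ of dimension $k$, fixes its vertices, and acts co-compactly on it.

Moreover, for every integer $m \geq 1$ the following are equivalent:
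\begin{enumerate}
\item $\Lambda$ contains a subgroup isomorphic to $\Zb^m$,
\item $\Cc$ contains a properly embedded simplex of dimension $m$,
\item there is a quasi-isometric embedding of $\Rb^m$ into $\Lambda$.
\end{enumerate}
\end{theorem}

A convex co-compact group is word hyperbolic exactly when its core contains no properly embedded simplex of dimension two, and in that case it is projective Anosov~\cite[Theorem 1.15]{DGK}. A group dividing $\Omega$ is word hyperbolic exactly when $\Omega$ is strictly convex~\cite[Theorem 1.1]{B1}. So Theorem~\ref{thm:main} has the following consequences.

\begin{corollary} \
\begin{enumerate}
\item A convex co-compact group which does not contain $\Zb^2$ is word hyperbolic and projective Anosov.
\item If $\Lambda$ divides $\Omega$, then $\Omega$ is strictly convex if and only if $\Lambda$ does not contain $\Zb^2$.
\item The largest rank of a free Abelian subgroup is a quasi-isometry invariant among convex co-compact groups.
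\end{enumerate}
\end{corollary}

\begin{remark} \
\begin{enumerate}
\item Not every simplex of dimension $k$ need have a co-compact stabilizer. The domain of positive definite $3\times 3$ matrices is divisible and contains uncountably many properly embedded triangles.
\item Islam--Zimmer prove Theorem~\ref{thm:IZ} more generally for \emph{naive} convex co-compact groups, where the core is replaced by any non-empty invariant closed convex subset with compact quotient. We do not know whether Theorem~\ref{thm:main} holds in that generality. Our proof constructs new simplices, and we need Lemma~\ref{lem:saturated} to keep them inside $\Cc$.
\end{enumerate}
\end{remark}

For symmetric domains, simplices of top dimension with co-compact stabilizer are provided by Prasad--Raghunathan~\cite{PR}. The closest earlier results for general domains concern situations where the simplices form a locally finite family. Benoist~\cite{B4} treated divisible domains of dimension three, and Bobb~\cite{Bobb} treated simplices of codimension one in divisible domains. Islam--Zimmer treated convex co-compact groups whose maximal simplices are isolated~\cite{IZrel}, and showed that this is the case when the boundary faces meeting $\overline{\Cc}$ have dimension at most one~\cite{IZone}. Local finiteness can fail even for irreducible non-symmetric divisible domains, as the examples of Blayac--Viaggi~\cite{BV} show.

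The main content of Theorem~\ref{thm:main} is its first assertion, which gives (2)~$\Rightarrow$~(1). The implication (3)~$\Rightarrow$~(2) is an analogue of a theorem of Kleiner~\cite{K} and follows from a standard differentiation argument. In a related direction, Islam--Rago~\cite{IR} study the number $k$ for quasi-homogeneous domains and show that compact simplices of larger dimension are uniformly slim.

The key step in the proof involves no group. Ordering the vertices of a simplex determines a flag of boundary faces, which is the analogue of a Weyl chamber at infinity. Theorem~\ref{thm:coherent} provides a closed family of $k$-dimensional simplices in which the set of simplices sharing a flag with $S$ depends continuously on $S$. This replaces local product structure in an argument modeled on the Anosov closing lemma. To find the family, we use Benz\'ecri's rescaling method~\cite{Ben} to turn any branching of simplices into a linear family of branchings, and then maximize the dimensions of these linear families. The device of comparing two simplices by moving along the walls of Weyl chambers is borrowed from the rigidity theory of higher rank Abelian actions, see for instance~\cite{KS}.

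\subsection{Outline of the paper} Sections~\ref{sec:notations} and~\ref{sec:frames} set up the language of cones and frames. Theorem~\ref{thm:coherent} is proved in Sections~\ref{sec:last} and~\ref{sec:other}. In Section~\ref{sec:groups} we check that it applies to convex co-compact groups, and we bound the dimension of quasi-flats. Section~\ref{sec:closing} contains the closing lemma, and Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:main}.

\section{Some notations}\label{sec:notations}

By a \emph{cone} we mean a closed convex cone $C \subset \Rb^d$ which has non-empty interior and contains no line. Let $C^*$ be the set of linear functionals which are non-negative on $C$, and write $x \leq y$ when $y-x \in C$. The \emph{faces} of $C$ are the closed sets
\[
F(x) := \{ y \in C : y \leq tx \text{ for some } t>0\}, \qquad x \in C.
\]
A point $o \in \Int C$ defines the norm $\norm{x}_o := \inf\{ t>0 : -to \leq x \leq to\}$. Together with $o$, this norm determines the cone, since $C = \{ t(o+x) : t \geq 0, \ \norm{x}_o \leq 1\}$.

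Cones converge if their intersections with the Euclidean unit ball converge in the Hausdorff sense. For cones with marked interior points, $(C_n,o_n) \to (C,o)$ if and only if $o_n \to o$ and the associated norms converge. We will use three standard facts.

\begin{observation}\label{obs:basic} \
\begin{enumerate}
\item Given cones $C_n \subset \Rb^d$ and points $o_n \in \Int C_n$, there are $g_n \in \GL_d(\Rb)$ such that a subsequence of $g_n(C_n,o_n)$ converges to a cone with a marked interior point.
\item Let $q \in C$ and $x \in \Rb^d$. If $\eta(x)>0$ for every non-zero $\eta \in C^*$ with $\eta(q)=0$, then $x+tq \in \Int C$ for all large $t$.
\item Let $U$ be a locally compact metric space and let $u \mapsto K(u)$ be a map from $U$ to non-empty subsets of $\Rb^m$ which has closed graph. Then $U$ has a dense set of \emph{continuity points} $u_0$: whenever $u_n \to u_0$, every point of $K(u_0)$ is a limit of points of $K(u_n)$.
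\end{enumerate}
\end{observation}

\begin{proof} Part (1) is Benz\'ecri's theorem~\cite{Ben}. It suffices to place the unit balls of the norms between the Euclidean balls of radii $1$ and $\sqrt{d}$. If (2) fails, then the ray $x+\Rb_{\geq 0}\,q$ misses $\Int C$, and a separating functional contradicts the hypothesis. For (3), the function $u \mapsto \operatorname{dist}(x,K(u))$ is lower semicontinuous for each $x \in \mathbb{Q}^m$. By Baire's theorem these functions have a dense set of common points of continuity.
\end{proof}

\section{Frames}\label{sec:frames}

In this section we describe simplices in linear terms and state the key technical theorem.

\begin{definition} A \emph{frame of length $r$} in a cone $C$ is a tuple $\bv=(v_1,\dots,v_r) \in C^r$ such that $o(\bv):=v_1+\dots+v_r$ lies in $\Int C$ and $o(\bv)-v_i \in \partial C$ for every $i$. The second condition is equivalent to the existence of a \emph{dual frame}, that is, of $\xi_1,\dots,\xi_r \in C^*$ with $\xi_i(v_j)=\delta_{ij}$.

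For $J \subset \{1,\dots,r\}$ put $F_J(\bv) := F(\sum_{j \in J} v_j)$. The frame is \emph{tight} if there is never a face strictly between $F_J(\bv)$ and $F_{J \cup \{l\}}(\bv)$. Its \emph{flag} is the chain of faces $F_{\leq j}(\bv):=F_{\{1,\dots,j\}}(\bv)$, $1 \leq j \leq r$. We write $\bv \sim \bw$ when two frames have the same flag.
\end{definition}

\begin{example} In the cone of positive semi-definite $r \times r$ matrices, a basis $e_1,\dots,e_r$ of $\Rb^r$ gives the tight frame $v_i = e_ie_i^{\top}$. Two such frames have the same flag exactly when the bases define the same flag of subspaces.
\end{example}

The group $\Rb_{>0}^r$ acts on frames by $a\bv := (a_1v_1,\dots,a_rv_r)$, and this action preserves flags.

\begin{definition} A \emph{system of rank $r$} is a non-empty closed subset $\Xc$ of the space of pairs $(C,\bv)$, with $C \subset \Rb^d$ a cone and $\bv$ a frame of length $r$ in $C$, such that
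\begin{enumerate}
\item $\Xc$ is $\GL_d(\Rb)$-invariant,
\item if $(C,\bv) \in \Xc$, then $\bv$ is tight, and
\item if $(C,\bv) \in \Xc$ and $\bw \sim \bv$, then $(C,\bw) \in \Xc$.
\end{enumerate}
A subset $\Yc \subset \Xc$ is \emph{invariant} if it is preserved by $\GL_d(\Rb)$ and $\Rb_{>0}^r$. It is \emph{coherent} if the following holds: whenever $(C_n,\bv_n) \to (C,\bv)$ in $\Yc$ and $(C,\bw) \in \Yc$ satisfies $\bw \sim \bv$, there are, along a subsequence, $(C_n,\bw_n) \in \Yc$ with $\bw_n \sim \bv_n$ and $\bw_n \to \bw$.
\end{definition}

\begin{theorem}\label{thm:coherent}(see Section~\ref{sec:other}) Every system contains a non-empty closed invariant coherent subset.
\end{theorem}

For the rest of the section fix a system $\Xc$. Given any sequence $(C_n,\bv_n)$ in $\Xc$, Observation~\ref{obs:basic}(1) provides $g_n \in \GL_d(\Rb)$ such that $g_n(C_n,\bv_n)$ converges in $\Xc$ along a subsequence. We call this \emph{normalizing} the sequence. The normalizing maps will always be denoted by $g_n$, and we pass to subsequences without changing notation.

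\begin{lemma}\label{lem:dual} Each $(C,\bv) \in \Xc$ has a unique dual frame $(\xi_i)$, which depends continuously on $(C,\bv)$. There is $M \geq 1$, depending only on $\Xc$, such that
\begin{equation}\label{eq:dom}
x \leq M \sum_{i=1}^r \xi_i(x) v_i \quad \text{for all } x \in C.
\end{equation}
\end{lemma}

\begin{proof} Let $(\xi_i)$ be any dual frame. For $l \notin J$, the face $F_{J \cup \{l\}}(\bv) \cap \ker \xi_l$ contains $F_J(\bv)$ and misses $v_l$, so it equals $F_J(\bv)$. Hence $\sum \xi_i$ is positive on $C \setminus \{0\}$. Since $\abs{\xi_i(x)} \leq \norm{x}_{o(\bv)}$, dual frames subconverge to a dual frame along any convergent sequence in $\Xc$. Normalizing a sequence of supposed counterexamples, we obtain a constant $M_0$ such that $x \leq M_0 \sum_i \xi_i(x)\, o(\bv)$ for all pairs in $\Xc$, all dual frames, and all $x \in C$. Apply this to $a\bv$ with $a_i = \xi_i(x)+\epsilon$ and let $\epsilon \to 0$. This gives~\eqref{eq:dom} with $M=rM_0$.

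The possible choices of $\xi_i$ form a compact convex set. Let $\xi_i$ be an extreme point of it and $\xi_i'$ any of its points. By~\eqref{eq:dom} we have $\xi_i' \leq M\xi_i$ on $C$, so $\xi_i + (\xi_i-\xi_i')/M$ also lies in this set. Therefore $\xi_i'=\xi_i$. Continuity follows from uniqueness.
\end{proof}

By~\eqref{eq:dom} and tightness,
\begin{equation}\label{eq:faces}
F_J(\bv) = C \cap \bigcap_{l \notin J} \ker \xi_l \qquad \text{and} \qquad F_{\{j\}}(\bv) = \Rb_{\geq 0}\, v_j.
\end{equation}
By uniqueness, an element of $C^*$ which vanishes on all $v_j$ with $j \neq i$ is a multiple of $\xi_i$.

For $(C,\bv), (C,\bw) \in \Xc$ define the non-negative matrix
\[
P(\bv,\bw) := \big(\xi_i(w_j)\big)_{1 \leq i,j \leq r},
\]
where $(\xi_i)$ is dual to $\bv$. From the definition and~\eqref{eq:dom} we have, entry by entry,
\begin{equation}\label{eq:P}
P(a\bv,a\bw)_{ij} = \frac{a_j}{a_i}P(\bv,\bw)_{ij} \qquad \text{and} \qquad P(\bu,\bw) \leq M\, P(\bu,\bv)P(\bv,\bw).
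\end{equation}
A matrix is \emph{unitriangular} if it is upper triangular with ones on the diagonal.

\begin{lemma}\label{lem:P} \
\begin{enumerate}
\item $\bv \sim \bw$ if and only if $P(\bv,\bw)$ is upper triangular. In this case its diagonal entries are positive.
\item Suppose $(C_n,\bv_n) \to (C,\bv)$ in $\Xc$ and the matrices $P(\bv_n,\bw_n)$ are bounded and unitriangular. Then a subsequence of $\bw_n$ converges to a frame $\bw \sim \bv$.
\item Suppose $P(\bv,\bw)$ is unitriangular, and $\tau \in \Rb^r$ satisfies $\tau_i>\tau_j$ whenever $i \neq j$ and $P(\bv,\bw)_{ij} \neq 0$. Fix $j$. If $\eta \in C^*$ vanishes on all $v_l$ with $\tau_l > \tau_j$, then $\eta(w_j)=\eta(v_j)$.
\end{enumerate}
\end{lemma}

\begin{proof} (1) By~\eqref{eq:faces}, the matrix is upper triangular exactly when $F_{\leq j}(\bw) \subset F_{\leq j}(\bv)$ for all $j$. Tightness of $\bw$ then gives equality, by descending induction on $j$. In this case $w_j \notin F_{\leq j-1}(\bv)$, so $\xi_j(w_j)>0$.

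(2) By~\eqref{eq:dom}, a subsequence converges to some $\bw \in C^r$. By~\eqref{eq:faces}, $w_j$ lies in $F_{\leq j}(\bv) \setminus F_{\leq j-1}(\bv)$. Tightness of $\bv$ and induction give $F(w_1+\dots+w_j)=F_{\leq j}(\bv)$. In particular $\sum w_j \in \Int C$, and so the limit $\bw$ is a frame.

(3) Let $a_n := (n^{\tau_1},\dots,n^{\tau_r})$ and normalize $(C,a_n\bv)$. The matrices $P(a_n\bv,a_n\bw)$ tend to the identity. So by (2) and~\eqref{eq:faces}, the frames $g_na_n\bv$ and $g_na_n\bw$ have the same limit. Thus $\epsilon_n := \norm{n^{\tau_j}(w_j-v_j)}_{o(a_n\bv)} \to 0$, and
\[
\abs{\eta(w_j-v_j)} \leq \epsilon_n \sum_l n^{\tau_l-\tau_j}\eta(v_l) \leq \epsilon_n\, \eta(o(\bv)) \to 0. \qedhere
\]
\end{proof}

\section{Moving the last vertex}\label{sec:last}

Fix a system $\Xc$ of rank $r \geq 2$. We write its elements as $(C,\sigma,z)$, where $\sigma=(v_1,\dots,v_{r-1})$ and $z=v_r$. We also set $q:=v_1+\dots+v_{r-1}$ and $c:=\xi_r$. Up to scaling, $c$ is the only non-zero element of $C^*$ which vanishes on $q$. In this section we prove the following.

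\begin{theorem}\label{thm:boxes} There is a non-empty closed invariant subset $\Bc \subset \Xc$ such that the sets $B(\sigma):=\{ y : (C,\sigma,y) \in \Bc\}$ have the following properties.
\begin{enumerate}
\item If $(C_n,\sigma_n,z_n) \to (C,\sigma,z)$ in $\Bc$, then every point of $B(\sigma)$ is, along a subsequence, a limit of points of $B(\sigma_n)$.
\item If $(C,\sigma,z),(C,\sigma',z') \in \Bc$ and $(\sigma,z) \sim (\sigma',z')$, then $B(\sigma')=B(\sigma)$.
\item If $(C,\sigma,z) \in \Bc$ and, for every $y \in B(\sigma)$, the tuple $(\sigma',y)$ is a frame with $(\sigma',y) \sim (\sigma,z)$, then $B(\sigma')=B(\sigma)$.
\end{enumerate}
\end{theorem}

\subsection{Rulings} In the rest of this section the indices $i$ and $l$ range over $\{1,\dots,r-1\}$. To each $(C,\sigma,z) \in \Xc$ we attach the set
\[
Z := \{ y \in C : (\sigma,y) \text{ is a frame and } c(y)=1\}.
\]
Objects attached to $(C_n,\sigma_n,z_n)$ will carry the subscript $n$. For $y \in Z$ we have $(\sigma,y) \sim (\sigma,z)$, and we denote the dual frame of $(\sigma,y)$ by $(\xi_1^y,\dots,\xi_{r-1}^y,c)$. By Lemma~\ref{lem:P}(2), if $(C_n,\sigma_n,z_n) \to (C,\sigma,z)$, then every limit of points of $Z_n$ lies in $Z$. In particular $Z$ is closed in $\Rb^d$.

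\begin{lemma}\label{lem:Z} \
\begin{enumerate}
\item For $y,y' \in Z$, we have $\xi_i^y=\xi_i^{y'}$ if and only if $\xi_i^y(y')=0$. In this case $\eta(y)=\eta(y')$ for every $\eta \in C^*$ which vanishes on all $v_l$ with $l \neq i$.
\item The map $y \mapsto (\xi_1^y,\dots,\xi_{r-1}^y)$ is continuous, injective, and proper on $Z$.
\item If $(C_n,\sigma_n,z_n) \to (C,\sigma,z)$, $x_n \to x$, and $y_n=x_n+t_nv_{i,n} \in Z_n$, then $t_n$ is bounded. The projection $\Rb^d \to \Rb^d/\Rb v_i$ is injective and proper on $Z$.
\end{enumerate}
\end{lemma}

\begin{proof} (1) The first statement is the uniqueness of dual frames. The second is Lemma~\ref{lem:P}(3), with $\tau_i=\tau_r=0$ and all other entries of $\tau$ equal to $1$.

(2) Injectivity follows from (1) and~\eqref{eq:faces}. If the $\xi_i^{y_n}$ are bounded, then so are the matrices $P((\sigma,y_n),(\sigma,z))$. Normalize $(C,\sigma,y_n)$. By Lemma~\ref{lem:P}(2), $g_n(q+z)$ subconverges to an interior point of the limit cone. So $\norm{y_n}_{q+z}$ is bounded along a subsequence.

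(3) Applying $\xi_i^{z_n}$ to $y_n$ bounds $t_n$ from below. Since $c(x)=1$, Observation~\ref{obs:basic}(2) gives $t$ with $x+tq \in \Int C$. Then $x_n+tq_n \in C_n$ for large $n$, and applying $\xi_i^{y_n}$ gives $t_n \leq t$. This also proves properness. Finally, if $y$ and $y'=y+tv_i$ lie in $Z$, then $t=\xi_i^y(y') \geq 0$ and $-t = \xi_i^{y'}(y) \geq 0$.
\end{proof}

\begin{definition} Two points $y,y' \in Z$ are \emph{$i$-adjacent} if $\xi_l^y=\xi_l^{y'}$ for all $l \neq i$. An \emph{$i$-ruling of dimension $e \geq 0$} is a set $\ell \subset Z$ of pairwise $i$-adjacent points such that $E:=\Spanset(\ell \cup \{v_i\})$ has dimension $e+2$ and $\ell$ projects onto the affine space $\{ x \in E: c(x)=1\}/\Rb v_i$.

A set $W \subset Z$ is \emph{$(e_1,\dots,e_m)$-ruled} if, for each $i \leq m$, every point of $W$ lies on an $i$-ruling of dimension $e_i$ contained in $W$.
\end{definition}

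By Lemma~\ref{lem:Z}(3), a ruling satisfies $\ell = Z \cap E$, so it is closed and homeomorphic to $\Rb^e$. A point is a ruling of dimension zero. None of these notions changes when the vectors of $\sigma$ are rescaled.

\begin{lemma}\label{lem:limit_ruling} Suppose $(C_n,\sigma_n,z_n) \to (C,\sigma,z)$ and $\ell_n \subset Z_n$ is an $i$-ruling of dimension $e$ through $z_n$. After passing to a subsequence, there is an $i$-ruling of dimension $e$ through $z$, all of whose points are limits of points of $\ell_n$.
\end{lemma}

\begin{proof} We may assume that the associated subspaces $E_n$ converge to a subspace $E$. Given $x \in E$ with $c(x)=1$, choose $x_n \in E_n$ with $c_n(x_n)=1$ and $x_n \to x$. Let $y_n$ be the point of $\ell_n$ in $x_n+\Rb v_{i,n}$. By Lemma~\ref{lem:Z}(3), the sequence $y_n$ is bounded and converges to the unique point of $Z \cap (x+\Rb v_i)$. This point is $i$-adjacent to $z$, by continuity of dual frames.
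\end{proof}

Let $\Xc(e_1,\dots,e_m)$ be the set of $(C,\sigma,z) \in \Xc$ such that $z$ lies in an $(e_1,\dots,e_m)$-ruled subset of $Z$. This set is invariant. It is also closed, because by Lemma~\ref{lem:limit_ruling} the subsequential limits of points of ruled sets $W_n \subset Z_n$ form a ruled set.

Define $d_1,\dots,d_{r-1}$ successively, by taking $d_m$ to be the largest integer for which
\[
\Xc^{(m)} := \Xc(d_1,\dots,d_m)
\]
is non-empty. Put $\Xc^{(0)}:=\Xc$ and $Z^{(m)} := \{ y \in Z : (C,\sigma,y) \in \Xc^{(m)}\}$. Then $Z^{(m)}$ is closed, and it is the largest $(d_1,\dots,d_m)$-ruled subset of $Z$. The next proposition shows that $d_i$ controls all branching in the $i$-th direction, not only the branching which occurs in rulings.

\begin{proposition}\label{prop:span} For each $i$ the following holds at every point of $\Xc$.
\begin{itemize}
\item[$(*_i)$] Any set of pairwise $i$-adjacent points of $Z^{(i-1)}$ spans, together with $v_i$, a subspace of dimension at most $d_i+2$.
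\end{itemize}
\end{proposition}

We will prove this by induction on $i$. First we derive two consequences of the inductive hypothesis.

\subsection{Boxes} For $y \in Z^{(m)}$ define the \emph{box}
\[
B_m(y) := \big\{ u \in Z^{(m)} : \xi_l^u = \xi_l^y \text{ for all } l>m \big\}.
\]

\begin{lemma}\label{lem:box} Assume $(*_1),\dots,(*_m)$, and let $y \in Z^{(m)}$.
\begin{enumerate}
\item For each $u \in Z^{(m)}$, a unique point $\ip{u,y} \in B_m(y)$ has the same functionals $\xi_1,\dots,\xi_m$ as $u$. It depends continuously on $(u,y)$.
\item Every $(d_1,\dots,d_m)$-ruled set which contains $y$ contains $B_m(y)$.
\item If $(C_n,\sigma_n,z_n) \to (C,\sigma,z)$ in $\Xc^{(m)}$, then every point of $B_m(z)$ is, along a subsequence, a limit of points of $B_m(z_n)$.
\item There is a homeomorphism $B_m(y) \to \Rb^{d_1} \times \dots \times \Rb^{d_m}$ under which two points have the same $i$-th coordinate exactly when they have the same $\xi_i$.
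\end{enumerate}
\end{lemma}

\begin{proof} Let $i \leq m$. By $(*_i)$, an $i$-ruling of dimension $d_i$ contained in $Z^{(i-1)}$ is a full $i$-adjacency class of $Z^{(i-1)}$. So $y$ lies on exactly one such ruling $\ell_i(y)$, and $\ell_i(y)$ is contained in every $(d_1,\dots,d_m)$-ruled set containing $y$.

\medskip
\noindent\textbf{Claim:} For each $u \in Z^{(m)}$ there is $y' \in \ell_i(y)$ with $\xi_i^{y'}=\xi_i^u$.
\medskip

\noindent\emph{Proof of Claim:} Obtain $\sigma_n$ from $\sigma$ by multiplying $v_l$ by $n$ for all $l \neq i$. This divides $\xi_l^y$ by $n$ for $l \neq i$ and leaves $\xi_i^y$ unchanged. Normalize $(C,\sigma_n,y)$, with limit $(C_\infty,\sigma_\infty,y_\infty)$. By Lemma~\ref{lem:P}(2), $g_nu$ subconverges to a point $u_\infty \in Z_\infty^{(m)}$, which is $i$-adjacent to $y_\infty$. So $u_\infty \in \ell_i(y_\infty)$.

The ruling obtained from $g_n\ell_i(y)$ by Lemma~\ref{lem:limit_ruling} lies in $Z_\infty^{(m)}$, so it equals $\ell_i(y_\infty)$. Hence there are $y_n \in \ell_i(y)$ with $g_ny_n \to u_\infty$. Then $\xi_i^u(y_n) \to 0$ and $\xi_i^y(y_n)$ is bounded. By~\eqref{eq:dom}, $y_n$ subconverges to some $y' \in \ell_i(y)$, and $\xi_i^u(y')=0$. This proves the claim.

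\medskip

Moving along an $i$-ruling changes only $\xi_i$. So applying the claim for $i=1,\dots,m$ in turn produces $\ip{u,y}$. Uniqueness and continuity follow from Lemma~\ref{lem:Z}(2). If $u \in B_m(y)$, then $\ip{u,y}=u$, so $u$ is reached from $y$ by moving along $m$ rulings. This proves (2), and (3) follows by applying Lemma~\ref{lem:limit_ruling} $m$ times. The claim also shows that $u \mapsto (\xi_1^u,\dots,\xi_m^u)$ maps $B_m(y)$ onto the product of the sets $\{\xi_i^u : u \in \ell_i(y)\}$. With Lemma~\ref{lem:Z}(2), this gives (4).
\end{proof}

\begin{lemma}\label{lem:recognition} Assume $(*_1),\dots,(*_m)$. Let $h: \Rb^{d_1} \times \dots \times \Rb^{d_m} \to Z$ be continuous and proper. Suppose that for each $0 \leq j \leq m$,
\[
\xi_l^{h(x)}=\xi_l^{h(x')} \text{ for all } j<l<r \quad \Longleftrightarrow \quad x_l=x_l' \text{ for all } j<l \leq m.
\]
Then the image of $h$ is $(d_1,\dots,d_m)$-ruled.
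\end{lemma}

\begin{proof} We induct on $m$, the case $m=0$ being trivial. For fixed $t \in \Rb^{d_m}$, the image of $h(\cdot,t)$ is $(d_1,\dots,d_{m-1})$-ruled by induction. By Lemma~\ref{lem:box}(2), it equals $B_{m-1}(h(0,t))$.

Fix $y$ in the image of $h$ and put $f(t):=\ip{y,h(0,t)} \in B_{m-1}(h(0,t))$, using the bracket of $Z^{(m-1)}$. The map $f$ is continuous. It is injective and proper, because $f(t)$ lies in the image of $h(\cdot,t)$. Its values lie in $Z^{(m-1)}$, are $m$-adjacent to $y$, and include $y$. Let $E$ be the span of these values and $v_m$. By $(*_m)$, the affine space $\{x \in E : c(x)=1\}/\Rb v_m$ has dimension at most $d_m$. By Lemma~\ref{lem:Z}(3), $f$ induces a continuous proper injection of $\Rb^{d_m}$ into this space. By invariance of domain, the dimension equals $d_m$ and the injection is onto. So the image of $f$ is an $m$-ruling of dimension $d_m$.
\end{proof}

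\subsection{Proof of Proposition~\ref{prop:span}} Assume $(*_l)$ for $l<i$. Let $y_0,\dots,y_e \in Z^{(i-1)}$ be pairwise $i$-adjacent, with $y_0,\dots,y_e,v_i$ linearly independent. We must show that $e \leq d_i$. We do so by constructing a $(d_1,\dots,d_{i-1},e)$-ruled set at another point of $\Xc$.

Let $U:=B_{i-1}(y_0)$. For $u \in U$, the points $y_j(u):=\ip{u,y_j} \in B_{i-1}(y_j)$ are $i$-adjacent to $y_0(u)=u$. Define
\[
L_u : \Rb^{e+1} \times \Rb \to \Rb^d, \qquad L_u(s,t) := \sum_{j=0}^e s_jy_j(u)+tv_i.
\]
This linear map depends continuously on $u$ and is injective for $u$ near $y_0$. By Observation~\ref{obs:basic}(3), we can choose a continuity point $u_0$ of $u \mapsto L_u^{-1}(C)$ at which $L_{u_0}$ is injective. Then $K:=L_{u_0}^{-1}(C)$ contains no line.

Obtain $\sigma_n$ from $\sigma$ by dividing $v_l$ by $n$ for all $l \neq i$. Normalize $(C,\sigma_n,u_0)$, with limit $(C_\infty,\sigma_\infty,z_\infty) \in \Xc^{(i-1)}$. By Lemma~\ref{lem:P}(2), we may assume that the points $g_ny_j(u_0)$ converge to pairwise $i$-adjacent points $y_{j,\infty} \in Z_\infty^{(i-1)}$. Let $U_\infty:=B_{i-1}(z_\infty)$. For $u \in U_\infty$, define $y_{j,\infty}(u)$ and $L_{u,\infty}$ by the same formulas as above.

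\medskip
\noindent\textbf{Claim:} For all $u \in U_\infty$, $x \in \Rb^{e+2}$, and $t_l \geq 0$,
\begin{equation}\label{eq:split}
L_{u,\infty}(x)+\sum_{l \neq i} t_lv_{l,\infty} \in C_\infty \quad \Longleftrightarrow \quad x \in K.
\end{equation}

\noindent\emph{Proof of Claim:} By Lemma~\ref{lem:box}(3), along a subsequence $u=\lim g_nu_n$ with $u_n \in U$. Then $n\,\xi_l^{u_0}(u_n)$ is bounded for $l<i$, while $\xi_l^{u_0}(u_n)=0$ for $l \geq i$. So $u_n \to u_0$, by~\eqref{eq:dom} and~\eqref{eq:faces}.

In particular, $\xi_i^{u_n}(y_j(u_n))$ is bounded. By~\eqref{eq:dom}, $y_j(u_n)$ is then at most a fixed multiple of $v_i+u_n$, and so $g_ny_j(u_n)$ is bounded. Any limit of this sequence lies in $Z_\infty^{(i-1)}$, has the same $\xi_l$ as $u$ for $l<i$, and has the same $\xi_l$ as $y_{j,\infty}$ for $l \geq i$. Hence it is $y_{j,\infty}(u)$. We conclude that $g_nL_{u_n} \to L_{u,\infty}$.

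If $x \in K$, then by the choice of $u_0$ there are $x_n \to x$ with $L_{u_n}(x_n) \in C$. Thus $L_{u,\infty}(x) \in C_\infty$, which gives one implication. Conversely, suppose first that the vector in~\eqref{eq:split} lies in $\Int C_\infty$. Then
\[
L_{u_n}(x)+\frac1n\sum_{l \neq i} t_lv_l \in C
\]
for large $n$, and in the limit $L_{u_0}(x) \in C$. The general case follows by adding $\epsilon(q_\infty+u)$ and letting $\epsilon \to 0$. This proves the claim.

\medskip

Since $K$ contains no line, the claim shows that $L_{u,\infty}$ is injective. Let $s \in \Rb^{e+1}$ satisfy $\sum s_j=1$. By Observation~\ref{obs:basic}(2), $L_{u,\infty}(s,0)+tq_\infty \in C_\infty$ for large $t$, and then $(s,t) \in K$. As $K$ is closed and contains no line, there is a least $t$ with $(s,t) \in K$. Call it $t(s)$ and set
\[
w(s,u) := L_{u,\infty}(s,t(s)) \in C_\infty.
\]

We check that $w:=w(s,u)$ lies in $Z_\infty$. Since $c_\infty(w)=1$, we have $q_\infty+w \in \Int C_\infty$. For $l \neq i$, the functional $\xi_l^u$ vanishes on $q_\infty+w-v_{l,\infty}$. Finally, $q_\infty+w-v_{i,\infty} \notin \Int C_\infty$, by~\eqref{eq:split} and the minimality of $t(s)$. So $w \in Z_\infty$, and $w$ is $i$-adjacent to $u$. Consequently, for fixed $u$ the points $w(s,u)$ form an $i$-ruling of dimension $e$.

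Now fix $s$ and let $u,u' \in U_\infty$. The points $y_{j,\infty}(u)$ and $y_{j,\infty}(u')$ have the same $\xi_i$. By Lemma~\ref{lem:Z}(1), the functional $\eta:=\xi_i^{w(s,u)}$ takes the same value on them. Hence $\eta(w(s,u'))=\eta(w(s,u))=0$. So $\xi_i^{w(s,u)}$ is independent of $u$, while $\xi_l^{w(s,u)}=\xi_l^u$ for $l \neq i$. By Lemmas~\ref{lem:Z}(2) and~\ref{lem:box}(4), the map $u \mapsto w(s,u)$ satisfies the hypotheses of Lemma~\ref{lem:recognition} with $m=i-1$. Its image is therefore $(d_1,\dots,d_{i-1})$-ruled.

Thus the set of all $w(s,u)$ is $(d_1,\dots,d_{i-1},e)$-ruled, and $e \leq d_i$. \qed

\subsection{Proof of Theorem~\ref{thm:boxes}} Let $\Bc:=\Xc^{(r-1)}$. For $(C,\sigma,z) \in \Bc$ we have $B(\sigma)=\Rb_{>0}\,B_{r-1}(z)$, so (1) follows from Lemma~\ref{lem:box}(3).

To prove (2) it is enough, by symmetry and since $z \in B(\sigma)$ is arbitrary, to show that $z \in B(\sigma')$. Rescale $(\sigma',z')$ so that $P((\sigma,z),(\sigma',z'))$ is unitriangular. Consider the closed set $U':=\{ y \in B(\sigma') : c(y)=1\}$, and suppose that $z \notin U'$. By~\eqref{eq:dom} and~\eqref{eq:faces}, the function
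\[
y \longmapsto \max_l\, n^l\xi_l^z(y)
\]
is proper and positive on $U'$. Let $t_n>0$ be its minimum, attained at $y_n$. Put $a_n:=(t_nn^{-1},\dots,t_nn^{-(r-1)},1)$ and normalize $(C,a_n(\sigma,z))$, with limit $(C_\infty,\sigma_\infty,z_\infty)$.

By~\eqref{eq:P}, the matrices $P(a_n(\sigma,z),a_n(\sigma',y_n))$ are bounded, and their first $r-1$ columns tend to those of the identity. So $g_na_n(\sigma',y_n)$ subconverges to a frame of the form $(\sigma_\infty,y_\infty)$. Applying (1) to this sequence, we find $y_n' \in B(\sigma')$ with $g_ny_n' \to z_\infty$. As $c(y_n') \to 1$, we may take $y_n' \in U'$. But then $n^l\xi_l^z(y_n')/t_n \to 0$ for all $l$, which contradicts the definition of $t_n$.

For (3), let $y,y' \in B_{r-1}(z)$. By~\eqref{eq:faces}, the equality $\xi_l^y=\xi_l^{y'}$ holds for all $l>j$ exactly when $y' \in F(v_1+\dots+v_j+y)$. This face does not change when $\sigma$ is replaced by $\sigma'$. Hence the parametrization of $B_{r-1}(z)$ in Lemma~\ref{lem:box}(4) satisfies the hypotheses of Lemma~\ref{lem:recognition} at the point $(C,\sigma',z)$. So $(C,\sigma',z) \in \Bc$, and (2) applies. \qed

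\section{Moving the other vertices}\label{sec:other}

In this section we prove Theorem~\ref{thm:coherent} by passing to a system of smaller rank. We keep the notation of Theorem~\ref{thm:boxes}.

\begin{definition} Let $(C,\sigma,z) \in \Bc$. A subspace $E \subset \ker c$ containing the vectors of $\sigma$ is \emph{admissible for $\sigma$} if, for all $x \in E$, $y \in B(\sigma)$, and $t \geq 0$,
\[
x+ty \in C \quad \Longrightarrow \quad x \in C.
\]
\end{definition}

The span of $\sigma$ is admissible. Let $m$ be the largest dimension of an admissible subspace, over all points of $\Bc$.

\begin{observation}\label{obs:admissible} \
\begin{enumerate}
\item If $E$ is admissible for $\sigma$, then $G:=C \cap E$ is a cone in $E$ and $\sigma$ is a tight frame in $G$. The norm of $(G,q)$ is the restriction of $\norm{\cdot}_{q+z}$.
\item If moreover $\sigma' \sim \sigma$ is a frame in $G$, then $(\sigma',z) \sim (\sigma,z)$, $B(\sigma')=B(\sigma)$, and $E$ is admissible for $\sigma'$.
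\item If $(C_n,\sigma_n,z_n) \to (C,\sigma,z)$ in $\Bc$, $E_n$ is admissible for $\sigma_n$, and $E_n \to E$, then $E$ is admissible for $\sigma$.
\end{enumerate}
\end{observation}

\begin{proof} For $y \in B(\sigma)$ we have $C \cap (E \oplus \Rb y) = G \oplus \Rb_{\geq 0}\,y$, and this slice meets $\Int C$. So a tuple $\sigma' \in G^{r-1}$ is a frame in $G$ exactly when $(\sigma',y)$ is a frame in $C$. The statement about norms also follows. The order defined by $G$ is the restriction of the order defined by $C$, so the faces of $G$ generated by two points are nested exactly when the corresponding faces of $C$ are. This gives (1) and, with Theorem~\ref{thm:boxes}(3), also (2).

For (3), let $x=\lim x_n$ with $x_n \in E_n$, and use Theorem~\ref{thm:boxes}(1) to write $y=\lim y_n$ with $y_n \in B(\sigma_n)$. If $x+ty \in \Int C$, then for large $n$ we have $x_n+ty_n \in C_n$, hence $x_n \in C_n$. So $x \in C$. In general, add $\epsilon(q+y)$ and let $\epsilon \to 0$.
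\end{proof}

\begin{lemma}\label{lem:theta} Suppose that $(C,\sigma,z),(C,\sigma',z') \in \Bc$ and $(\sigma,z) \sim (\sigma',z')$. Let $E$ and $E'$ be $m$-dimensional admissible subspaces for $\sigma$ and $\sigma'$. Then there is a linear isomorphism $\theta: E' \to E$ which maps $C \cap E'$ onto $C \cap E$ and fixes each vector of $\sigma'$.
\end{lemma}

\begin{proof} By Theorem~\ref{thm:boxes}(2), $B(\sigma)=B(\sigma')$. Put $V:=E+E' \subset \ker c$ and $U:=\{ y \in B(\sigma) : c(y)=1\}$. For $y \in U$ let
\[
\Phi(y) := \{ \eta|_V : \eta \in C^*, \ \eta(y)=0, \ \eta(q)=1\}.
\]
These sets are non-empty. The map $\Phi$ has closed graph, because $\eta(q+y)=1$ and $q+y \in \Int C$. Choose a continuity point $y_0 \in U$ and let
\[
K := \{ x \in V : \phi(x) \geq 0 \text{ for all } \phi \in \Phi(y_0)\}.
\]
Let $q'$ be the sum of the vectors of $\sigma'$, so that $F(q')=F(q)$. By Observation~\ref{obs:basic}(2), if $x \in K$ and $\epsilon>0$, then
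\begin{equation}\label{eq:tangent}
x+\epsilon q+ty_0 \in C \quad \text{and} \quad x+\epsilon q'+ty_0 \in C \quad \text{for large } t.
\end{equation}
So admissibility gives $K \cap E=C \cap E$ and $K \cap E' = C \cap E'$.

Normalize $(C,\sigma,ny_0)$, with limit $(C_\infty,\sigma_\infty,z_\infty) \in \Bc$. The norms $\norm{\cdot}_{q+ny_0}$ are non-increasing in $n$, so the maps $g_n$ are bounded. We may assume that $g_n|_V$ converges to a linear map $\psi : V \to \ker c_\infty$.

\medskip
\noindent\textbf{Claim:} For $x \in V$, $y \in B(\sigma_\infty)$, and $t \geq 0$, we have $\psi(x)+ty \in C_\infty$ if and only if $x \in K$.
\medskip

\noindent\emph{Proof of Claim:} Since $g_ny_0 \to 0$, \eqref{eq:tangent} implies that $\psi(K) \subset C_\infty$. For the converse we may assume, after adding $\epsilon(q_\infty+y)$, that $\psi(x)+ty \in \Int C_\infty$. By Theorem~\ref{thm:boxes}(1), along a subsequence $y=\lim g_n(s_ny_n)$ with $s_n>0$ and $y_n \in U$. Applying the dual frames shows that $s_n/n \to c_\infty(y)>0$ and that $s_n\xi_l^{y_0}(y_n)$ is bounded for $l<r$. Hence $y_n \to y_0$, by~\eqref{eq:dom} and~\eqref{eq:faces}. For large $n$ we have $x+ts_ny_n \in C$, and so $\phi(x) \geq 0$ for all $\phi \in \Phi(y_n)$. By the choice of $y_0$, it follows that $x \in K$. This proves the claim.

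\medskip

By the claim, $\psi^{-1}(C_\infty)=K$ and $\psi(V)$ is admissible for $\sigma_\infty$. So $\dim \psi(V) \leq m$. The sets $K \cap E$ and $K \cap E'$ contain no line, so $\psi$ is injective on $E$ and on $E'$. Therefore $\psi(E)=\psi(V)=\psi(E')$, and $\theta:=(\psi|_E)^{-1} \circ \psi|_{E'}$ maps $C \cap E'$ onto $C \cap E$.

Let $v_j'$ be a vector of $\sigma'$. Then $\theta v_j'-v_j' \in \ker \psi \subset K \cap (-K)$. So this difference is annihilated by $c$ and by every element of $C^*$ vanishing on $y_0$. In particular, it is annihilated by the dual frame of $(\sigma',y_0)$. Since $\theta v_j' \in C$, \eqref{eq:faces} gives $\theta v_j'=v_j'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:coherent}} We induct on the rank $r$. If $r=1$, then all the cones are rays and $\Xc$ itself is coherent.

Suppose $r \geq 2$. Let $\Xc'$ be the set of pairs in $\Rb^m$ which are linearly isomorphic to some $(C \cap E,\sigma)$, where $(C,\sigma,z) \in \Bc$ and $E$ is an $m$-dimensional admissible subspace for $\sigma$. We identify isomorphic pairs when speaking of membership in $\Xc'$ or in its invariant subsets.

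The set $\Xc'$ is closed. Indeed, consider a convergent sequence of its elements, and let $\iota_n : \Rb^m \to E_n$ identify them with $(C_n \cap E_n,\sigma_n)$. After normalizing, we may assume that $(C_n,\sigma_n,z_n) \to (C,\sigma,z)$. By Observation~\ref{obs:admissible}(1), the maps $\iota_n$ are isometric embeddings with respect to convergent sequences of norms. So they subconverge to an isometric embedding $\iota$. Its image $E$ is admissible by Observation~\ref{obs:admissible}(3). Since the norm and the marked point determine the cone, $\iota$ identifies the limit pair with $(C \cap E,\sigma)$.

With Observation~\ref{obs:admissible}(1) and (2), this shows that $\Xc'$ is a system of rank $r-1$. Let $\Yc' \subset \Xc'$ be given by induction. Define $\Yc$ to be the set of $(C,\sigma,z) \in \Bc$ which have an $m$-dimensional admissible subspace $E$ with $(C \cap E,\sigma) \in \Yc'$. This set is non-empty and invariant.

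Suppose $(C_n,\sigma_n,z_n) \in \Yc$ converges to $(C,\sigma,z)$. Pass to a subsequence so that the corresponding subspaces $E_n$ converge to a subspace $E$. By Observation~\ref{obs:admissible}, $E$ is admissible. Further, $(C_n \cap E_n,\sigma_n) \to (C \cap E,\sigma)$ once we identify these subspaces with $\Rb^m$ by a convergent sequence of isomorphisms. So $(C \cap E,\sigma) \in \Yc'$, and $\Yc$ is closed.

Suppose in addition that $(C,\sigma',z') \in \Yc$ and $(\sigma',z') \sim (\sigma,z)$. By Lemma~\ref{lem:theta}, $\sigma'$ is a frame in $C \cap E$ and $(C \cap E,\sigma') \in \Yc'$. It has the same flag as $\sigma$ in $C \cap E$. Since $\Yc'$ is coherent, along a subsequence there are frames $\sigma_n' \sim \sigma_n$ in $C_n \cap E_n$ with $(C_n \cap E_n,\sigma_n') \in \Yc'$ and $\sigma_n' \to \sigma'$. By Theorem~\ref{thm:boxes}, the point $z' \in B(\sigma')=B(\sigma)$ is a subsequential limit of points $z_n' \in B(\sigma_n)$. By Observation~\ref{obs:admissible}(2), $(C_n,\sigma_n',z_n') \in \Yc$ and $(\sigma_n',z_n') \sim (\sigma_n,z_n)$. Thus $\Yc$ is coherent. \qed

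\section{The frames of a convex co-compact group}\label{sec:groups}

For the rest of the paper, fix $\Omega$, $\Lambda$, $\Cc$, and $k$ as in Theorem~\ref{thm:main}, and put $r:=k+1$. The set $\Cc$ is closed in $\Omega$, and its ideal boundary $\partiali\Cc := \overline{\Cc} \cap \partial\Omega$ is a union of open faces of $\Omega$, see~\cite[Section 4]{DGK}.

It is convenient to replace $\Omega$ by
\[
\Omega_1 := \{ x \in \Omega : H_\Omega(x,\Cc)<1\},
\]
which is a $\Lambda$-invariant properly convex domain~\cite[Proposition 4.5]{IZ}. Convergent sequences at bounded Hilbert distance have their limits in the same open face~\cite[Proposition 5.2]{IZ}. Therefore $\overline{\Omega_1} \cap \partial\Omega=\partiali\Cc$.

Let $C$ be a cone over $\overline{\Omega_1}$, and let $D \subset C$ be the union of $\{0\}$ and the rays over $\overline{\Cc}$. Let $\Gamma \leq \GL_d(\Rb)$ consist of all lifts of elements of $\Lambda$ which preserve $C$. Using the lifts of determinant $\pm1$, we write $\Gamma = \Lambda \times \Rb_{>0}$. This group acts properly and co-compactly on $D \cap \Int C$, which is the union of the rays over $\Cc$.

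Frames of length $p$ in $C$ whose vectors lie in $D$ are exactly the lifts of the ordered vertex sets of properly embedded simplices of dimension $p-1$ in $\Cc$. So their largest length is $r$. Let $X$ be the set of those of length $r$. Then $\Gamma$ acts properly and co-compactly on $X$.

The next lemma is a version of the bisaturation property in~\cite{DGK}.

\begin{lemma}\label{lem:saturated} A proper face of $C$ which meets $D \setminus \{0\}$ is contained in $D$.
\end{lemma}

\begin{proof} Otherwise there is a segment $[x,v] \subset \partial\Omega_1$ with $v \in \partiali\Cc$ and $x \notin \partiali\Cc$. Then $[x,v) \subset \Omega$, and all its points are at distance exactly $1$ from $\Cc$. Choose $x_n \in [x,v)$ tending to $v$, and $\gamma_n \in \Lambda$ such that $\gamma_nx_n$ subconverges to some $y \in \Omega$. Then $H_\Omega(y,\Cc)=1$. Since $H_\Omega(x,x_n) \to \infty$, both $\gamma_nx$ and $\gamma_nv$ subconverge to points of $\overline{\Omega_1} \cap \partial\Omega = \partiali\Cc$. The point $y$ lies on the segment between these limits. So $y \in \Cc$, a contradiction.
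\end{proof}

\begin{lemma}\label{lem:approx} Suppose that for every $\epsilon>0$ there are $y_1,\dots,y_p \in D$ with sum in $\Int C$, and $\eta_1,\dots,\eta_p \in C^*$, such that $\eta_i(y_i)=1$ and $\eta_i(y_j) \leq \epsilon$ for $i \neq j$. Then $p \leq r$.
\end{lemma}

\begin{proof} Use $\Gamma$ to move $\sum y_j$ into a fixed compact subset of $\Int C$. Then the $y_j$ and the $\eta_i$ stay bounded as $\epsilon \to 0$. They subconverge to a frame of length $p$ with vectors in $D$ and to a dual frame.
\end{proof}

\begin{proposition}\label{prop:system} Suppose $r \geq 3$. Then every frame with the same flag as an element of $X$ lies in $X$, and $\Xc := \GL_d(\Rb) \cdot \{ (C,\bv) : \bv \in X\}$ is a system of rank $r$.
\end{proposition}

\begin{proof} Let $\bv \in X$ and $\bw \sim \bv$. By Lemma~\ref{lem:saturated}, the face $F_{\leq r-1}(\bv)$ lies in $D$, and hence so do $w_1,\dots,w_{r-1}$. Since $r \geq 3$, the face $F(w_1+w_r)$ is proper. So $w_r \in D$ as well.

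If $\bv$ is not tight, there is a chain of faces $\{0\}=F_0 \subsetneq F_1 \subsetneq \dots \subsetneq F_{r+1}=C$ in which $F_r$ contains some $v_j$. Then $F_r \subset D$, so we can write $F_j=F(y_j)$ with $y_j \in D$ for all $1 \leq j \leq r+1$. Fix $\epsilon>0$. We rescale the $y_j$ and choose the $\eta_j$ one index at a time. First shrink $y_j$ so that $\eta_i(y_j) \leq \epsilon$ for $i<j$. Since $y_j \notin F_{j-1}$, the vector $\epsilon^{-1}(y_1+\dots+y_{j-1})-y_j$ is not in $C$. Choose $\eta_j \in C^*$ negative on this vector, scaled so that $\eta_j(y_j)=1$. Now Lemma~\ref{lem:approx} gives $r+1 \leq r$, which is absurd.

Finally, suppose that $g_n(C,\bv_n)$ converges, where $\bv_n \in X$. Using $\Gamma$, we may assume that $\bv_n \to \bv \in X$. The $g_n$ are isometries between convergent sequences of norms, so they subconverge to some $g \in \GL_d(\Rb)$. The limit is then $g(C,\bv)$, and $\Xc$ is closed.
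\end{proof}

By the \v{S}varc--Milnor lemma, $\Lambda$ is finitely generated and its orbit maps to $(\Cc,H_{\Omega_1})$ are quasi-isometries.

\begin{proposition}\label{prop:quasiflat} If there is a quasi-isometric embedding $f:\Rb^m \to \Lambda$, then $m \leq k$.
\end{proposition}

\begin{proof} The Thompson metric on $\Int C$ is
\[
d_T(x,y) := \max_{\eta \in C^* \setminus \{0\}} \abs{\log \eta(x)-\log\eta(y)}.
\]
It is $\Gamma$-invariant, and satisfies $d_T(x,y) \geq H_{\Omega_1}([x],[y])$ and $d_T(e^tx,x)=\abs{t}$. Fix $o \in D \cap \Int C$ and put $p:=m+1$. Then $\varphi(x,t):=e^tf(x)o$ is a quasi-isometric embedding of $\Rb^p$ into $(D \cap \Int C,d_T)$. Let $L$ be its multiplicative constant.

For each pair $y,y' \in \mathbb{Q}^p$ and each $n \geq 1$, choose $\eta_n$ realizing $d_T(\varphi(ny),\varphi(ny'))$ and consider the function
\[
x \longmapsto \frac1n \log \frac{\eta_n(\varphi(nx))}{\eta_n(\varphi(0))}.
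\]
Along a diagonal subsequence, these functions converge pointwise for every pair. The limits form a countable family $\Hc$ of $L$-Lipschitz functions on $\Rb^p$, with $\sup_{h \in \Hc}\abs{h(x)-h(x')} \geq \abs{x-x'}/L$ for all $x,x'$. Hence for every unit vector $w$ and $t>0$,
\[
\frac{t}{L} \leq \int_0^t \sup_{h \in \Hc}\abs{\partial_wh(x+sw)}\,ds.
\]
By the Lebesgue differentiation theorem and Fubini's theorem, $\sup_h \abs{\partial_wh} \geq 1/L$ almost everywhere. Apply this to a countable dense set of directions and use Rademacher's theorem. We obtain a point $x$ at which all $h \in \Hc$ are differentiable and their differentials span $(\Rb^p)^*$.

Choose $h_1,\dots,h_p \in \Hc$ whose differentials at $x$ form a basis, and let $w_1,\dots,w_p$ be the dual basis. For small $t>0$, the points $x_j:=x+tw_j$ satisfy $h_i(x_j)<h_i(x_i)$ when $j \neq i$. If $\eta_{i,n}$ are the functionals defining $h_i$, this implies that
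\[
\frac{\eta_{i,n}(\varphi(nx_j))}{\eta_{i,n}(\varphi(nx_i))} \to 0 \qquad (j \neq i).
\]
So $p \leq r$ by Lemma~\ref{lem:approx}.
\end{proof}

\section{A closing lemma}\label{sec:closing}

\begin{theorem}\label{thm:closing} If $r \geq 3$, then there are $\gamma \in \Gamma$, $\bw \in X$, and $0<b_1<\dots<b_r$ such that $\gamma w_j=b_jw_j$ for all $j$.
\end{theorem}

The proof occupies this section. By Proposition~\ref{prop:system} and Theorem~\ref{thm:coherent}, there is a non-empty closed invariant coherent set $\Yc \subset \Xc$. Let
\[
Y:=\{ \bv \in X : (C,\bv) \in \Yc\}.
\]
This set is non-empty, closed, and invariant under $\Gamma$ and $\Rb_{>0}^r$. By Proposition~\ref{prop:system}, applying coherence to a sequence in $Y$ produces frames in $Y$.

We call $\bv,\bw \in Y$ \emph{$\kappa$-close} if $\kappa^{-1}o(\bv) \leq o(\bw) \leq \kappa\, o(\bv)$. In this case the entries of $P(\bv,\bw)$ and $P(\bw,\bv)$ are at most $\kappa$. The frames which are $\kappa$-close to some element of a given compact subset of $Y$ form a compact set. Define
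\[
\delta(\bv,\bw) := \max_{i>j} P(\bv,\bw)_{ij}.
\]
By Lemma~\ref{lem:P}(1), $\delta(\bv,\bw)=0$ if and only if $\bv \sim \bw$.

Put $N:=(4rM)^2$, $\lambda:=2N^2$, and $a:=(\lambda,\lambda^2,\dots,\lambda^r)$. From~\eqref{eq:P} we obtain
\begin{equation}\label{eq:delta}
\delta(a\bv,a\bw) \leq \lambda^{-1}\delta(\bv,\bw) \qquad \text{and} \qquad \delta(\bv',\bw') \leq N\delta(\bv,\bw),
\end{equation}
where the second estimate holds whenever $\bv' \sim \bv$ and $\bw' \sim \bw$ are $4$-close pairs.

\begin{lemma}\label{lem:step} There is $\epsilon>0$ with the following property. If $\bv,\bw \in Y$ are $2$-close and $\delta(\bv,\bw) \leq \epsilon$, then there is $\bw' \in Y$ such that $\bw' \sim \bw$, $\bw'$ is $2$-close to $\bv$, and $a\bw'$ is $\frac32$-close to $a\bv$.
\end{lemma}

\begin{proof} Otherwise there are counterexamples $\bv_n,\bw_n$ with $\delta(\bv_n,\bw_n) \to 0$. Using $\Gamma$, we may assume that $\bv_n \to \bv$ and $\bw_n \to \bw$ in $Y$. Then $\bv \sim \bw$. By coherence, along a subsequence there are $\bw_n' \in Y$ with $\bw_n' \sim \bw_n$ and $\bw_n' \to \bv$. For large $n$ these have the required properties, a contradiction.
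\end{proof}

We say that $\bw$ \emph{shadows} $\bv$ if they satisfy the hypotheses of Lemma~\ref{lem:step}. In this case $\bw'$ will denote a frame provided by the lemma. By~\eqref{eq:delta}, it satisfies $\delta(a\bv,a\bw') \leq \epsilon/2$.

The element $a$ acts on the compact space $\Gamma \backslash Y$, and so it has a recurrent point $\Gamma\bv$. Choose $n \geq 1$ and $\gamma \in \Gamma$ such that $\bv^*:=\gamma^{-1}a^n\bv$ is very near $\bv$. Precisely, we require that every $\bw \in Y$ which is $\frac32$-close to $\bv^*$ and has $\delta(\bv^*,\bw) \leq \epsilon/2$ shadows $\bv$. This is possible by the continuity of dual frames. Define
\[
\bv_{pn+s} := \gamma^pa^s\bv \qquad (p \in \Zb, \ 0 \leq s<n).
\]
Then, for every $t \in \Zb$, if $\bw$ shadows $\bv_t$, the frame $a\bw' \sim \bw$ shadows $\bv_{t+1}$.

\begin{lemma}\label{lem:flag} There are frames $\bw_t \in Y$, $t \in \Zb$, with a common $\gamma$-invariant flag, such that $\bw_t$ shadows $\bv_t$.
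\end{lemma}

\begin{proof} Starting from $\bv_{-p}$ and iterating, we obtain frames with a common flag which shadow $\bv_t$ for all $t \geq -p$. Let $p \to \infty$ and take a diagonal limit. This gives frames $\bw_t$, $t \in \Zb$, which have a common flag and shadow $\bv_t$.

The frames $\bu_t:=\gamma\bw_{t-n}$ have the same two properties. Two frames which are $2$-close to a third are $4$-close to each other. So~\eqref{eq:delta} gives
\[
\delta(\bw_{t+1},\bu_{t+1}) \leq N\delta(a\bw_t',a\bu_t') \leq \frac{N}{\lambda}\delta(\bw_t',\bu_t') \leq \frac{N^2}{\lambda}\delta(\bw_t,\bu_t) = \frac12\delta(\bw_t,\bu_t).
\]
Since $\delta(\bw_t,\bu_t) \leq 4$ for all $t \in \Zb$, all these numbers vanish. Hence $\gamma$ preserves the flag of the $\bw_t$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:closing}} For frames with the same flag, the diagonal entries of $P$ are multiplicative:
\begin{equation}\label{eq:cocycle}
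P(\bu,\bw)_{jj}=P(\bu,\bv)_{jj}\,P(\bv,\bw)_{jj} \qquad (\bu \sim \bv \sim \bw).
\end{equation}
To see this, rescale $\bw$ so that $P(\bv,\bw)$ is unitriangular. Then apply Lemma~\ref{lem:P}(3), with $\tau_l=-l$, to the $j$-th dual functional of $\bu$. In particular, for $4$-close frames with the same flag, the diagonal entries lie in $[1/4,4]$.

In Lemma~\ref{lem:flag} we may replace $\bw_n$ by $\gamma\bw_0$. Let $b=(b_1,\dots,b_r)$ be the diagonal of $P(\bw_0,\gamma\bw_0)$. Applying~\eqref{eq:cocycle} along the chain $\bw_t,\bw_t',a\bw_t',\bw_{t+1}$ shows that $P(\bw_t,\bw_{t+1})_{jj}$ lies in $[\lambda^j/16,16\lambda^j]$. Multiplying over $0 \leq t<n$ gives
\[
b_j/b_{j+1} \leq \mu := (256/\lambda)^n<1.
\]

Let $Q$ be the closed set of $\bu \in X$ for which $P(\bw_0,\bu)$ is unitriangular. By~\eqref{eq:cocycle}, the matrix $P$ of any two elements of $Q$ is unitriangular, and the map $T(\bu):=\gamma b^{-1}\bu$ preserves $Q$. On $Q$ define
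\[
\rho(\bu,\bw) := \max_{i<j} P(\bu,\bw)_{ij}^{1/(j-i)}.
\]
By~\eqref{eq:faces}, $\rho(\bu,\bw)=0$ only if $\bu=\bw$. By~\eqref{eq:P}, for $\bu,\bv,\bw \in Q$,
\[
\rho(T\bu,T\bw) \leq \mu\rho(\bu,\bw) \qquad \text{and} \qquad \rho(\bu,\bw) \leq rM\max\{\rho(\bu,\bv),\rho(\bv,\bw)\}.
\]
Choose $p \geq 1$ with $rM\mu^p \leq 1$. Then $T^p$ maps the set
\[
\{ \bu \in Q : \rho(\bw_0,\bu) \leq rM\rho(\bw_0,T^p\bw_0)\}
\]
into itself, and this set is compact by Lemma~\ref{lem:P}(2). So the sequence $T^{ps}\bw_0$, $s \geq 0$, has an accumulation point $\bw \in Q$. Since $\rho(T^{ps}\bw_0,T^{ps+1}\bw_0) \to 0$, we have $T\bw=\bw$. That is, $\gamma\bw=b\bw$. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

By Selberg's lemma, the infinite finitely generated linear group $\Lambda$ is virtually torsion-free. In particular it has an element of infinite order. Apply Theorem~\ref{thm:IZ} to a maximal Abelian subgroup containing this element. This shows that $k \geq 1$. When $k=1$, it also gives the first assertion of Theorem~\ref{thm:main}, and $\Lambda$ contains $\Zb^k$.

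Suppose $k \geq 2$, and let $\gamma$, $\bw$, and $b$ be given by Theorem~\ref{thm:closing}. After multiplying $\gamma$ and $b$ by a scalar, we may assume that $\gamma \in \Lambda$. Let $S \subset \Cc$ be the $k$-dimensional simplex defined by $\bw$, let $(\xi_i)$ be the dual frame of $\bw$, and let $H$ be the centralizer of $\gamma$ in $\Lambda$.

By the uniqueness of dual frames, $\xi_i \circ \gamma=b_i\xi_i$. If $g \in H$, then $gw_j \in C$ is an eigenvector of $\gamma$ with eigenvalue $b_j$. The $b_i$ are distinct, so $\xi_i(gw_j)=0$ for $i \neq j$. By~\eqref{eq:faces}, $gw_j$ is a positive multiple of $w_j$. Thus $H$ preserves $S$ and fixes its vertices.

To see that $H$ acts co-compactly on $S$, we use the centralizer argument of~\cite[Section 7]{IZ}, which goes back to Ruane~\cite{R}. Since $\gamma$ acts diagonally on $S$, the function $x \mapsto H_\Omega(x,\gamma x)$ is equal to a constant $R$ on $S$. Let $\Cc_0 \subset \Cc$ be a compact set with $\Lambda \cdot \Cc_0=\Cc$. If $g \in \Lambda$ and $g\Cc_0$ meets $S$, then $g^{-1}\gamma g$ moves some point of $\Cc_0$ by the distance $R$. By properness, only finitely many elements of $\Lambda$ do so. Hence these $g$ lie in finitely many cosets $Hg_1,\dots,Hg_s$. The $H$-translates of the compact set $S \cap \bigcup_j g_j\Cc_0$ therefore cover $S$.

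Let $H_0 \leq H$ be a torsion-free subgroup of finite index. It acts faithfully, properly, and co-compactly on $S$ by positive diagonal transformations. These transformations form a group isomorphic to $\Rb^k$, so $H_0 \cong \Zb^k$. Let $A$ be a maximal Abelian subgroup of $\Lambda$ containing $H_0$ and $\gamma$. Then $H_0 \leq A \leq H$, so $A$ and $S$ satisfy the first assertion of the theorem.

It remains to check that each of (1), (2), and (3) is equivalent to $m \leq k$. If $m \leq k$, then $\Zb^m \leq \Zb^k \leq \Lambda$, which is (1). Further, for $\bv \in X$ the tuple $(v_1,\dots,v_m,v_{m+1}+\dots+v_r)$ is a frame, which gives (2). A properly embedded simplex of dimension $m$ is isometric to an $m$-dimensional normed space~\cite[Example 3.1]{IZ}, which gives (3). Conversely, the inequality $m \leq k$ follows from (1) by Theorem~\ref{thm:IZ}, from (2) by the definition of $k$, and from (3) by Proposition~\ref{prop:quasiflat}. \qed

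\end{document}
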